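# Freeze Tag in General Metrics: a poly(log log log n)-Approximation in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Freeze Tag Problem, one awake robot must wake up a swarm as early as possible, and every robot helps as soon as it is awake. In the Euclidean plane, a time proportional to the radius of the swarm always suffices. In a general metric space this is false, and the best published approximation ratio for $n$ robots is $O(\sqrt{\log n})$, from 2003. We give a randomized polynomial-time algorithm with ratio $O((\log\log\log n)^7)$. The same ratio follows for the minimum-diameter spanning tree of a metric under arbitrary degree bounds of at least 3. The main tool is a branching random walk that avoids collisions while remembering only $O(\log n)$ bits of its past.

## 1 Introduction

A swarm that saves energy by sleeping has to be restarted. In the Freeze Tag Problem (FTP), a robot is woken up by a visit from an awake robot, and robots move at unit speed. The *makespan* is the time of the last wake-up.

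Gavoille, Hanusse, Le Bouder and Marcé [GHLM25] determined the worst-case makespan in the plane when the positions are unknown. Their algorithms rely on the fact that robots at known positions can be woken up in time proportional to their radius. This fails for travel times in a building or a road network, where the optimum can exceed the radius by a factor of order $\log n$. A schedule must then find the groups of robots that multiply quickly, and use them in the right order. How well this can be done in polynomial time has been a central question since the problem was introduced.

### 1.1 State of the art

**General metrics.** Arkin, Bender, Fekete, Mitchell and Skutella [ABFMS06] introduced the FTP. They observed that an $O(\log n)$-approximation is easy, and proved that any ratio below $5/3$ is NP-hard. Könemann, Levin and Sinha [KLS05] obtained $O(\sqrt{\log n})$ through degree-bounded minimum-diameter spanning trees. To our knowledge, no better ratio has been published.

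**Special metrics.** Constant ratios are known for stars [ABFMS06] and for unweighted graphs with one robot per vertex [ABGHM03]. There is an approximation scheme in fixed dimension [ABFMS06]. Recent work concerns the worst ratio between makespan and radius in the plane [BCGH24, AAB25], and a variant with return [BGHLMM26].

**Related techniques.** The idea of recruiting a team in a dense region first is used in [ABFMS06, BCGH24], and teams are central in [GHLM25]. Sampling a tree from the top down, conditionally on earlier choices, comes from Steiner tree and arborescence problems [GKR00, BCG09, Rot11]. Conditioning on logarithmically many choices takes quasi-polynomial time, and this is the cost we have to avoid. We also use color coding [AYZ95], an iteration in the spirit of fractional packing [PST95], and the random orders and telescoping ball sizes of [CKR05, FRT04].

### 1.2 The Model

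**Wake-up trees.** An instance is a set $X$ of $n$ robots, a metric $d$ and a source $s\in X$. Robots may share a position. A *binary tree* is a rooted tree on distinct robots in which each node has at most two children. The depth of a node is the length of its path from the root. A *wake-up tree* is a binary tree whose root has at most one child.

**Problem Definition.** The FTP asks for a wake-up tree rooted at $s$ that spans $X$ and has minimum depth, denoted $\mathrm{OPT}$.

**Conventions.** Logarithms are in base 2, and $\lambda=\log\log\log n$. We assume that $n$ exceeds a large constant. Let $R=\max_v d(s,v)\le \mathrm{OPT}$, and assume $R>0$. Adding $R/n$ to the distance between any two distinct robots changes every depth by at most $R$. We therefore assume that these distances lie in $[R/n,3R]$.

### 1.3 Contributions

**Theorem 1.** *There is a randomized polynomial-time algorithm that, in every metric, returns with high probability a solution of the FTP with makespan $O((\log\log\log n)^7)\cdot\mathrm{OPT}$.*

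**Corollary 1.** *The same ratio can be achieved for the minimum-diameter spanning tree of a metric in which each vertex $v$ has a degree bound $\Delta(v)\ge3$. No degree bound is violated.*

| Result | Ratio | Reference |
|---|---|---|
| NP-hardness | below $5/3$ | [ABFMS06] |
| Any schedule without idle robots | $O(\log n)$ | [ABFMS06] |
| Filtering, divide and conquer | $O(\sqrt{\log n})$ | [KLS05] |
| This paper | $O((\log\log\log n)^7)$ | Theorem 1 |

*Table 1: Approximability of the FTP in general metrics.*

**Roadmap.** Section 2 states the building blocks. Section 3 describes Algorithm GROW, which finds a large shallow tree of small degree. Section 4 uses it to wake up the whole swarm, and Section 5 lists open questions. Sections 6 to 8 contain the deferred proofs.

## 2 Building Blocks

### 2.1 Reducing degrees

The next lemma is the standard rearrangement of children by distance.

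**Lemma 1 (Rewiring).** *Let $T$ be a rooted tree in a pseudometric space, in which node $u$ has $\Delta_u$ children. Choose integers $b_u\ge1$. One can rewire $T$ so that the root has at most one child and each former child of $u$ has at most $b_u+1$ children. Depths grow by a factor at most $\max_u\mu_u$, where $\mu_u=2\log_{b_u}\Delta_u+3$ if $b_u\ge2$, and $\mu_u=2\Delta_u$ if $b_u=1$.*

Consider a digraph of out-degree at most $\Delta$. Take a shortest-path tree, and apply Lemma 1 with $b=2$ and then with $b=1$. This gives a wake-up tree, at the cost of a factor $O(\log 2\Delta)$.

### 2.2 Parts and cores

A *part* of a rooted tree is a connected set of nodes. Its highest node is its *top*.

**Lemma 2 (Partition).** *For every integer $w\ge 1$, a binary tree can be partitioned into parts with between $w$ and $2w-1$ nodes, and a remainder of fewer than $w$ nodes.*

Suppose a part $P$ has been cut into at least $H$ subparts. Order them by the tree distance from the top of $P$ to their tops. The *$H$-core* of $P$ is the union of the paths to the first $H$ tops. It is a binary tree inside $P$ with at least $H$ nodes, and $\rho(P)$ denotes its depth. The other subparts are *far*. Their tops are at tree distance at least $\rho(P)$ from the top of $P$.

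### 2.3 Finders and hubs

**Definition 1.** A *$(\kappa,\alpha)$-finder for size $M$*, where $\kappa,\alpha\ge1$, takes $X'\subseteq X$ and $r>0$. It either fails or returns a binary tree in $X'$ with $M$ nodes and depth at most $\alpha r$. It must succeed with probability at least $1/2$ whenever $X'$ contains a binary tree with at least $M^\kappa$ nodes and depth at most $r$.

The output of a finder can be checked, so repetition makes its error probability negligible.

**Lemma 3 (Small sizes).** *For $M\le\lceil\log n\rceil$ there is a polynomial-time $(1,1)$-finder.*

A *hub* $a$ is a binary tree on $|a|$ robots, with a root $c_a$ and a *radius* $r_a$ at least equal to its depth. A single robot is a hub of radius 0. For distinct hubs, put
$$d'(a,b)=r_a+d(c_a,c_b)+r_b .$$
With $d'(a,a)=0$, this is a pseudometric.

**Lemma 4 (Packing).** *Given $X'\subseteq X$ and a $(\kappa,\alpha)$-finder for size $M\ge2$, polynomially many calls yield disjoint hubs of size $M$ with the following property, with high probability. Every binary tree in $X'$ with at least $M^\kappa$ nodes and depth $\rho$ meets a hub of radius at most $2\alpha\rho$.*

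**Lemma 5 (Routes).** *Let $P_0\supset\dots\supset P_{m+1}$ be parts of a binary tree of depth at most $r$, each a far subpart of the previous one. For $j\le m$, let $a_j$ be a hub of radius at most $2\alpha\rho(P_j)$ that meets the core of $P_j$. Then the sequence formed by the root, $a_0,\dots,a_m$ and the top of $P_{m+1}$ has $d'$-length at most $11\alpha r$.*

**Lemma 6 (Expansion).** *Let $T$ be a rooted tree of hubs in which each hub $a$ has at most $3|a|$ children. Suppose each robot lies in at most $Q$ of these hubs. One can compute a wake-up tree, rooted at the root of the top hub, in which the depth of every $c_a$ is $O(\log 2Q)$ times the $d'$-depth of $a$.*

### 2.4 Sets with many holes

The last building block is a discrete form of the classical fact that porous sets are small.

**Lemma 7 (Holes).** *Let $F$ be a nonempty subset of an interval of $W$ integers. For $i\in F$, let $\nu(i)$ count the powers of two $q\le W$ such that $[i-4q,i]$ contains $\lfloor q/2\rfloor$ consecutive integers outside $F$. Then*
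$$\sum_{i\in F}\nu(i)=O\big(|F|\log(2W/|F|)\big).$$

## 3 Growing a large tree

Let $Y$ be a finite metric space. A *$(D,h,B,\rho)$-scheme* is a complete $D$-ary tree of height $h$, with nodes labeled by points of $Y$, such that:

- a point labels at most $B$ nodes of any one level;
- along each root-to-leaf path, the distances between consecutive labels sum to at most $\rho$.

**Theorem 2.** *There is a constant $C$ with the following property. Let $h\ge2$, $J\ge\max(C,\log h)$ and $B\ge(hJ\log|Y|)^{10}$ be integers, and let $L=\lceil\log J\rceil$. Suppose $Y$ has a $(D,h,B,\rho)$-scheme with $D\ge B^{CL^3}$.*

*Given $Y,h,J,B,\rho$, Algorithm GROW returns with probability at least $2/3$ a digraph on $Y$ of out-degree at most $B^2$. In this digraph, some point reaches at least $B^{h/(CL)-3}$ points by paths of length at most $CL\rho$. The running time is $|Y|^{O(1)}B^{O(hJL^3)}$.*

The tree is grown by a random walk that branches whenever it recruits a point. Two branches rarely collide if each recruit is hard to predict from every earlier state of the walk. Enforcing this requires some memory of the past, which the walk keeps in a stack. The difficulty is to show that stacks with short descriptions suffice.

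### 3.1 Runs and lists

Rescale so that $\rho=h/10$. Join any two points of $Y$ at distance $\delta\le\rho$ by a new path of $\lceil\delta\rceil$ edges. The result is an unweighted graph $\Gamma$ with $N\le h|Y|^2$ vertices. Between points of $Y$, its distance is at least the distance in $Y$. Fix a uniformly random order $\prec$ on its vertices. We use the parameters
$$\eta=\frac1{C_1L},\qquad k=\lceil C_2L^3\rceil,\qquad S=\lceil C_3(\log N+hJk\log B)\rceil,\qquad K=2^{S+1}B^{2h+1}.$$
The constants $C_1,C_2,C_3,C$ are chosen large enough, in this order. In particular, $2(\log K+1)\le B$.

A *stack* is a sequence of items $(t,p)$, where $p$ is a vertex and the times $t$ increase. We write $\sigma\cdot(t,p)$ for a push. If $\sigma$ has at least two items, $t^-(\sigma)$ is the time of its second-to-last item.

A *run* is a sequence of stacks $\sigma_0,\dots,\sigma_h$. The stack $\sigma_0$ is a single item $(0,p_0)$. The stack $\sigma_i$ is a nonempty prefix of $\sigma_{i-1}$ followed by an item $(i,p_i)$, and $p_i$ is the *waypoint* at time $i$. At step $i$ the run may also *recruit* one point of $Y$, which it visits between $p_{i-1}$ and $p_i$. The *length* of the run is the total distance traveled in $\Gamma$.

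The algorithm accumulates runs and keeps two kinds of counters:

- $\#(\sigma)$ counts the runs that contain the stack $\sigma$;
- $\#(\sigma,i,y)$ counts the runs that recruit $y$ at step $i$ and have $\sigma$ as a prefix of $\sigma_{i-1}$.

For each $\sigma$ with at least two items and each later time $i$, it keeps an append-only list $\mathrm{List}(\sigma,i)$ of points, initially empty. A recruit $y$ at step $i$ is *fresh* if $y\notin\mathrm{List}(\sigma,i)$ for every prefix $\sigma$ of $\sigma_{i-1}$ with at least two items.

### 3.2 Admissible stacks

A *program* starts from the empty stack and has at most $B$ instructions of the following kinds.

- (I1) Name any vertex.
- (I2) Name the $j$-th vertex, in the order $\prec$, of a ball of integer radius at most $2h$ around a named vertex.
- (I3) Name the $j$-th entry of $\mathrm{List}(\sigma\cdot(t,z),i)$, where $\sigma$ is a prefix of the current stack and $z$ is named.
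- (I4) Push $(t,z)$, where $z$ is named.

An instruction is encoded by $O(\log B)$ bits, plus $\log N$ bits for (I1) and $2\log j$ bits for (I2) and (I3). A stack is *admissible* if a program of at most $S$ bits produces it. Since the lists are append-only, a valid program never changes its output. So at most $2^{S+1}$ stacks are ever admissible.

### 3.3 The algorithm

> **Algorithm GROW**
>
> 1. **Search.** Repeat $K$ times:
>    - Find a run of length at most $500h$, with admissible stacks and at least $\eta h$ recruits, all fresh. Fail if there is none.
>    - Update the counters.
>    - Append $y$ to $\mathrm{List}(\sigma,i)$ if it is absent and $\#(\sigma,i,y)\ge\max\{1,\,B^{-2(i-t^-(\sigma))}\#(\sigma)\}$.
> 2. **Branching.** Start one *line* at the first stack of a random run. A line at stack $\sigma$ picks a uniformly random run containing $\sigma$ and copies its next step. It dies if it enters a stack with $\#(\sigma)<B^{2h}$. After each recruit it splits into $B$ independent lines.
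> 3. **Pruning.** Two distinct recruiting events *clash* if they have the same step and the same point. Keep the lines that survive to the end, have length at most $4000h/\eta$, and contain no clashing event. Join consecutive recruits of the kept lines by arcs.
> 4. **Repetition.** Perform steps 2 and 3 independently $B^{h+4}$ times, and return the largest digraph.

Each search is a dynamic program over triples (admissible stack, number of recruits, length). This gives the running time of Theorem 2. The rest of the theorem follows from three lemmas, proved in Section 7.

**Lemma 8 (Lists).** *At all times,*
$$|\mathrm{List}(\sigma,i)|\le B^{3(i-t^-(\sigma))},\qquad \#(\sigma,i,y)\le B^{-2(i-t^-(\sigma))}\#(\sigma)+1 .$$

**Lemma 9 (Existence of a run).** *With probability at least $9/10$ over $\prec$, the following holds. For all lists obeying the size bound of Lemma 8, a run as required in step 1 exists.*

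**Lemma 10 (Branching).** *If step 1 succeeds, then with probability at least $9/10$ the returned digraph has at least $B^{\eta h/2-3}$ points. Its out-degree is at most $B^2$, and one point reaches all others within distance $4000h/\eta$.*

## 4 Waking up the whole swarm

A hub of size $M_0$ behaves like a single node whose degree may be polynomial in $M_0$. Running GROW on hubs therefore turns a finder into a finder for a much larger size.

**Lemma 11 (Amplification).** *Let $\log n\le M_0\le M\le n$. Put $J=C'+2\lceil\log(\log M/\log M_0)\rceil$ for a large integer constant $C'$, and $L=\lceil\log J\rceil$. A polynomial-time $(\kappa,\alpha)$-finder for size $M_0$ yields an $\big(O(L(\kappa+L^3)),\,O(L\alpha)\big)$-finder for size $M$. It runs in time $n^{O(1)}M^{O(JL^4)}$.*

Hubs of $O(\log\log n)$ different sizes are then connected by a single minimum-cost flow.

**Theorem 3.** *Suppose there are polynomial-time $(\kappa,\alpha)$-finders for all sizes $2\le M\le n^{1/\kappa}$. Then the FTP has a randomized polynomial-time $O(\alpha\kappa\lambda)$-approximation.*

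*Proof of Theorem 1.* Lemma 3 handles the sizes up to $\lceil\log n\rceil$.

Apply Lemma 11 with $M_0=\lceil\log n\rceil$. Here $J=O(\log\log n)$ and $L=O(\lambda)$. We get polynomial-time $(O(\lambda^4),O(\lambda))$-finders for all sizes up to $M_1=\lceil n^{1/(\log\log n)^2}\rceil$.

Apply it again with $M_0=M_1$. Now $J=O(\lambda)$ and $L=O(\log\lambda)$. We get polynomial-time $(O(\lambda^4\log\lambda),O(\lambda\log\lambda))$-finders for all sizes up to $n^{1/\lambda^2}$.

Theorem 3 gives the ratio $O(\lambda^6\log^2\lambda)=O(\lambda^7)$. ∎

## 5 Discussion

Theorem 1 does not give a constant ratio, and the gap with the lower bound $5/3$ remains open. The exponent 7 has not been optimized. Still, tuning parameters will not remove the dependence on $\lambda$. For instance, a run loses some recruits whenever it pops its stack, and Lemma 7 only bounds by $O(L)$ the average number of scales at which a recruit is exposed to this loss.

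Two other questions remain. Can the algorithm be derandomized? Does a similar ratio hold when each robot has an energy budget, as in [GHLM25]? The flow of Theorem 3 may send a single robot across the whole instance.

## 6 Building blocks – details

*Proof of Lemma 1.* Sort the children of $u$ by their distance to $u$. Place them in this order in a $b_u$-ary tree filled level by level, and attach its root to $u$. The new path from $u$ to a former child $v$ has one edge of length at most $d(u,v)$. Its other edges have length at most $2d(u,v)$. There are at most $\log_{b_u}\Delta_u+1$ of them, or $\Delta_u-1$ if $b_u=1$. ∎

*Proof of Lemma 2.* Repeatedly detach a lowest node whose remaining subtree has at least $w$ nodes. That subtree has at most $2(w-1)+1$ nodes. ∎

*Proof of Lemma 3.* We use color coding [AYZ95]. Color the robots at random with $M$ colors. A fixed tree on $M$ nodes is colorful with probability at least $e^{-M}$. For each robot $v$ and color set $I$, compute the least depth of a binary tree rooted at $v$ that uses each color of $I$ exactly once. The recurrence chooses the children of $v$ and splits the remaining colors. It takes time $3^Mn^{O(1)}$, and we repeat it $O(e^M)$ times. ∎

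*Proof of Lemma 4.* Let $r$ run through $R/n,2R/n,4R/n,\dots$ until it exceeds $3nR$. For each $r$, call the finder on the remaining robots until it fails. Remove each returned tree and give it radius $\alpha r$. Consider a tree as in the statement, and the first $r\ge\rho$, so that $r\le2\rho$. When the finder fails for this $r$, some node of the tree has already been removed. ∎

*Proof of Lemma 5.* The tops of the parts lie on one path from the root, of length at most $r$. Since the subparts are far, $\sum_j\rho(P_j)\le r$. The root of $a_j$ is within $\rho(P_j)+r_{a_j}$ of the top of $P_j$. So replacing this top by $a_j$ adds at most $\rho(P_j)+2r_{a_j}\le5\alpha\rho(P_j)$ to each of two edges. ∎

*Proof of Lemma 6.* Distribute the children of each hub $a$ among its robots, at most three per robot. Add an arc from each robot to the roots of its assigned hubs. Together with the edges of the hubs, this gives a digraph of out-degree at most $5Q$. If $b$ is a child of $a$, it contains a path from $c_a$ to $c_b$ of length at most $2d'(a,b)$. Apply the remark after Lemma 1. ∎

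*Proof of Lemma 7.* Take the dyadic partitions of the integers, with a uniformly random shift. Let $i$ be uniform in $F$, and let $Q_u$ be its cell of length $u$. Entropies $\mathrm H$ are taken for a fixed shift.

Suppose $q\ge4$ is counted in $\nu(i)$. With probability at least $3/4$ over the shift, $Q_{16q}$ contains $[i-4q,i]$. In that case one of its 64 subcells of length $q/4$ misses $F$. Let $\pi_q$ be the probability, over $i$, that $Q_{16q}$ has such a subcell. Then
$$\mathrm H(Q_{q/4})-\mathrm H(Q_{16q})=\mathrm H(Q_{q/4}\mid Q_{16q})\le 6-\pi_q\log(64/63).$$
Sum this over the powers of two $q\in[4,W]$. The left side telescopes to six entropies of cells of length at most 32, minus six entropies of cells of length at least $W/4$. It is therefore at least $6\log|F|-O(1)$. Hence $\sum_q\pi_q=O(\log(2W/|F|))$. Averaging over the shift proves the lemma. ∎

## 7 Proofs for GROW

### 7.1 Lists and branching

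*Proof of Lemma 8.* Put $\theta=B^{-2(i-t^-(\sigma))}$. A point appended while $2^e\le\#(\sigma)<2^{e+1}$ has counter at least $\theta2^e$. Since $\sum_y\#(\sigma,i,y)\le\#(\sigma)$, at most $2/\theta$ points are appended for each $e$. So the list has at most $2(\log K+1)/\theta\le B/\theta$ entries.

The counter of $y$ increases only when $y$ is not in the list. Just before that, it is either 0 or less than $\theta\,\#(\sigma)$. This gives the second bound. ∎

*Proof of Lemma 10.* First consider a single line that never splits or dies. It is a Markov chain. By induction on $i$, its step $i$, together with $\sigma_{i-1}$, is distributed as in a uniformly random run.

Call a stack *rare* if $\#(\sigma)<B^{2h}$. The chain has at least $\eta h/2$ recruits with probability at least $\eta/2$. Its length exceeds $4000h/\eta$ with probability at most $\eta/8$. It meets a rare stack with probability at most $2^{S+1}B^{2h}/K\le\eta/8$. So with probability at least $\eta/4$ it is *successful*: it has $\eta h/2$ recruits or more, has length at most $4000h/\eta$, and meets no rare stack.

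We claim that for $1\le a<i$, every value of $\sigma_a$ and every $y$,
$$\Pr[\,y\text{ is recruited at step }i\text{ and }\sigma_a,\dots,\sigma_{i-1}\text{ are not rare}\mid\sigma_a\,]\le 2hB^{-2(i-a)}.\tag{1}$$
Let $t$ be the first time $\ge a$ that occurs in $\sigma_{i-1}$. The prefix $\sigma$ ending with that item is $\sigma_t$, and $t^-(\sigma)<a$.

Fix such a non-rare $\sigma$. Let $E$ be the event that $\sigma$ is a prefix of $\sigma_{i-1}$ and $y$ is recruited at step $i$. This event has probability $\#(\sigma,i,y)/K$, and it implies $\sigma_t=\sigma$. By Lemma 8,
$$\Pr[E\mid\sigma_t=\sigma]=\frac{\#(\sigma,i,y)}{\#(\sigma)}\le2B^{-2(i-a)}.$$
By the Markov property, the same bound holds given $\sigma_a$ and $\sigma_t=\sigma$. Summing over $t$ and averaging over $\sigma_t$ proves (1).

Now condition on one line of the branching process following a given successful trajectory. The lines that split off from it evolve independently. Those that split off at step $a$ have at most $B^{i-a}$ descendants at the start of step $i$. By (1), the expected number of clashes with the given line is at most
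$$\sum_i\sum_{a<i}B^{i-a}\cdot2hB^{-2(i-a)}\le4h^2/B\le1/2 .$$
A trajectory with $g$ recruits is followed, in expectation, by $B^g$ times its probability many lines. So the expected number of kept lines with a recruit is at least $B^{\eta h/2}\eta/8$.

At most $B$ lines share their last recruiting event, and a point occurs in at most $h$ kept events. So the expected number of points is at least $B^{\eta h/2}\eta/(8Bh)\ge2B^{\eta h/2-3}$. The number of points never exceeds $B^h$. One trial therefore succeeds with probability at least $B^{-h-3}$, and step 4 amplifies this.

Finally, the out-degree is at most $hB\le B^2$, and all lines share their first recruit. ∎

The rest of this section proves Lemma 9. We turn every leaf of the scheme into a run, and show that one of these runs is suitable. This construction is used only in the analysis.

### 7.2 Walks and blocks

Write $\mathrm{Ball}(z,r)$ for a ball of $\Gamma$. We assume the following property of $\prec$:

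> (R) For all balls $A\subseteq A'$ of radii at most $3h$, the first vertex of $A$ has rank at most $B|A'|/|A|$ in $A'$.

It fails for a given pair with probability at most $e^{1-B}$. So it holds for all pairs with probability at least $9/10$.

**Walks.** Fix a leaf of the scheme. Follow its labels along the added paths of $\Gamma$, waiting one step when two consecutive labels are equal. Let $Z_0,\dots,Z_h$ be the beginning of this walk. A step is *short* if it covers an entire edge of the scheme. At most $2\rho=h/5$ steps are not short.

A time $i\ge1$ is *good* if, for every $t<i$, at least half of the steps in $(t,i]$ are short. In particular, $Z_i$ is then a label. Going from right to left, cover the other times by disjoint intervals in which most steps are not short. This shows that at least $3h/5$ times are good.

**Blocks.** A *block* is an interval $v=(b,e]$ of times, of length $\ell=e-b$. Put $\ell_r=2h/2^{2^r}$, so that $\ell_0=h$ and $\ell_r^2/\ell_{r+1}=2h$. The *rank* of $v$ is the $r$ with $\ell_{r+1}<\ell\le\ell_r$.

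To split a block with $\ell\ge2$, we are given:

- the stack at time $b$;
- a set of *eligible* times, some of which are *captured*;
- for each time of $v$, a vertex called its *anchor*, and a *price*.

The split chooses boundaries inside $v$ from left to right, each with a waypoint. The stack at a new boundary is the stack at the previous one, with the new time and waypoint pushed. The intervals between boundaries are the *children* of $v$.

If $\ell<100$, every inner time is a boundary and its waypoint is its anchor. Otherwise put $G=\lfloor\ell/10\rfloor$ and $\gamma=\lceil\ell_{r+1}/100\rceil\le G/4$. Let $x$ be the last boundary, initially $b$, and let $\sigma$ be its stack. If $e-x\le3G$, then $(x,e]$ is the last child. If not, we make a *cut*:

1. **Start.** If $[x+\gamma,x+G]$ contains a captured time, let $t_0$ be the first one, and put $z_0=Z_{t_0}$. Otherwise let $t_0$ have minimum price in $(x+G/2,x+G]$, and let $z_0$ be its anchor. Put $g=t_0-x$.
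2. **Chain.** For $j=0,\dots,k-1$, define
$$A_j=\{\text{eligible } i\in(t_j,t_j+g/k]:\ Z_i\in\mathrm{List}(\sigma\cdot(t_j,z_j),i)\}.$$
Stop if $A_j$ is empty. Otherwise put $t_{j+1}=\max A_j$ and $z_{j+1}=Z_{t_{j+1}}$. All times of $U=\bigcup_jA_j$ become captured.
3. **Boundary.** Choose $j$ with $|A_j|$ minimum. The next boundary is $t_j$, with waypoint $z_j$. The times of this $A_j$ are *lost*.

The $A_j$ are disjoint, so a cut loses at most $|U|/k$ times. We also record three facts.

- (F1) $U\subseteq(x+g,x+2g]\subseteq v$, and the new child has length between $g$ and $2g$.
- (F2) We have $g\ge\gamma$. If $g\ge2\gamma$, then $[x+g/2,x+g)$ contains no captured time when the cut starts.
- (F3) A split uses at most 100 anchors. If $\ell\ge100$, every child has length at most $0.3\ell$. So at most $J+1$ split blocks are nested.

Blocks are split in one of two *modes*, defined below. A child with the same rank and mode as its parent inherits the captured times, as they stand just after the child is created. Any other block starts with none. Captures made inside a child are not passed back to the parent.

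### 7.3 Construction of the run

**Metric mode.** All times are eligible. The anchor of $t$ is the first vertex of $\mathrm{Ball}(Z_t,\ell/J)$, and its price is
$$\Delta_v(t)=\log\frac{|\mathrm{Ball}(Z_t,3\ell)|}{|\mathrm{Ball}(Z_t,\ell/J)|}\le\log N .$$
The *weight* $w(v)$ is the average price over $v$.

**Pieces.** The only piece of generation 0 is $(0,h]$. The *base stack* of a piece $P=(b,e]$ is $\beta_P=(0,Z_0)\cdot(b,Z_b)$, or just $(0,Z_0)$ if $b=0$.

Starting from $\beta_P$ and no captured times, split $P$ recursively in metric mode. Stop at a block if it has length 1, or if the blocks above it within $P$ have total weight more than $\log N$. The stopping blocks form the next generation.

A time $i\in P$ is *listed in $P$* if $b>0$ and $Z_i\in\mathrm{List}(\beta_P,i)$. Let $P_0\supset\dots\supset P_{n(i)}=\{i\}$ be the pieces containing $i$, up to the first singleton. Let $j(i)$ be the largest $j<n(i)$ such that $i$ is not listed in $P_j$. It exists, since nothing is listed in $P_0$.

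**Lemma 12.** *For some $j^*$, the set $T$ of good times with $j(i)=j^*$ has at least $3\eta h$ elements.*

*Proof.* Fix $t$. Over all generations, the split blocks containing $t$ are nested, and their lengths decrease geometrically. So any radius lies in $O(L)$ of their intervals $(\ell/J,3\ell]$. By telescoping, $\sum_{v\ni t}\Delta_v(t)=O(L\log N)$. Therefore
$$\sum_i\sum_{v\ni i}w(v)=\sum_t\sum_{v\ni t}\Delta_v(t)=O(hL\log N).$$
Every generation but the last contributes more than $\log N$ to $\sum_{v\ni i}w(v)$. So $n(i)$ has average $O(L)$, and $n(i)=O(L)$ for at least $9h/10$ times. At least $h/2$ of these times are good. The pigeonhole principle concludes. ∎

**The run.** Put $\sigma_0=(0,Z_0)$. At each endpoint $t>0$ of a piece of generation $j^*$, put $\sigma_t=(0,Z_0)\cdot(t,Z_t)$. Inside these pieces, use the metric splits above.

It remains to split each piece $Q=(b,e]$ of generation $j^*+1$. We split it recursively down to length 1 in *listed mode*, starting from the stack that it received at time $b$ (not from $\beta_Q$). In this mode:

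- the eligible times are those listed in $Q$;
- the anchor of $t$ is $Z_u$, where $u$ is the last time of $(b,t]$ listed in $Q$, or $u=b$ if there is none;
- all prices are 0.

Every time now has a stack, and these stacks form a run. By the definition of $j(i)$, a time of $T$ is eligible in every split block that contains it. The run recruits $Z_i$ at each $i\in T$ for which this recruit is fresh.

**Length.** Every waypoint or recruit at time $t$ is the first vertex of some $\mathrm{Ball}(Z_u,\varrho)$ with $u\le t$. The times $u$ never decrease along the run. The radius $\varrho$ is 0 except for metric anchors, where it is at most $\ell/J$. By (F3), the radii sum to at most $100(J+1)h/J\le200h$. So the run has length at most $h+400h$.

**Lemma 13.** *Every stack of this run is admissible.*

*Proof.* At the endpoints of the pieces of generation $j^*$, two instructions (I1) and two pushes suffice. For any other time $t$, let $P$ be its piece of generation $j^*$, and $Q$ its piece of the next generation. Use (I1) to name $Z_0$, $Z_t$, and the vertices of the walk at the left endpoints of $P$ and $Q$. Push $\beta_P$.

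Then descend through the blocks containing $t$, down to the one in which $t$ is an inner boundary. In each block, replay the split from the left, up to the child containing $t$. Name all the vertices $z_j$ of each cut, and push the waypoints of the boundaries that are at most $t$. This takes $O(Jkh)\le B$ instructions. We now count the bits.

*Chains.* In a block of rank $r$, each $z_{j+1}$ is named by (I3). So is a captured start, since it belongs to a set $A_j$ of a cut already replayed in a block of rank $r$. These lists have at most $B^{3\ell_r}$ entries. There are $O(\ell_r/\ell_{r+1})$ cuts in the block. The cost per block is $O(k(\ell_r^2/\ell_{r+1})\log B)=O(kh\log B)$.

*Listed anchors.* Such an anchor is either already named or an entry of some $\mathrm{List}(\beta_Q,u)$. It costs $O(h\log B)$ bits.

*Metric anchors.* If $t_0$ and $t$ lie in a block $v$ of length $\ell$, then
$$\mathrm{Ball}(Z_{t_0},\ell/J)\subseteq\mathrm{Ball}(Z_t,2\ell)\subseteq\mathrm{Ball}(Z_{t_0},3\ell).$$
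By (R), instruction (I2) names the anchor of $t_0$ with $2\Delta_v(t_0)+O(\log B)$ bits. This time minimizes the price among at least $\ell/100$ times of $v$, so $\Delta_v(t_0)\le100\,w(v)$. By the stopping rule, the weights on our descent sum to at most $2\log N$.

By (F3), the total is $O(\log N+Jkh\log B)$, which is at most $S$. ∎

### 7.4 Counting the fresh recruits

Let $i\in T$, and suppose that $Z_i$ is not fresh. Then $Z_i\in\mathrm{List}(\sigma_t,i)$ for some prefix $\sigma_t$ of $\sigma_{i-1}$. This prefix is not the base stack, because $i$ is not listed in its piece of generation $j^*$. So $t$ is an inner boundary of a block containing $i$, and it ends a child of length $W=t-t^-(\sigma_t)$. There are two cases.

- If $i-t\le W/(2k)$, then $W>1$, so $t$ was created by a cut. By (F1), $i-t\le g/k$. Hence $i$ was lost in that cut.
- If $i-t>W/(2k)$, we call the interval $(t,i]$ a *hit*.

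**Lemma 14.** *For every leaf, at most $\eta h$ times are lost.*

*Proof.* It suffices to show that $\sum|U|=O(L^2h)$, where the sum is over all cuts. Dividing by $k$ then gives the claim, for $C_2$ large enough.

A *zone* is a maximal family of blocks of equal rank and mode that is connected in the nesting tree. Only ranks $0,\dots,L$ have cuts, so a time belongs to at most $L+2$ zones with cuts.

For given $i$ and $q$, only $O(1)$ cuts have $i\in U$ and $q\le g<2q$. Indeed, by (F1) their children have lengths in $[q,4q)$ and lie within $4q$ of $i$. These children are disjoint or nested, and by (F3) no three are nested.

Fix a zone. Consider one of its cuts, with parameters $x_0,g_0$. Let $F\subseteq(x_0,x_0+2g_0]$ be the set of times that it captures for the first time in the zone. Any later cut of the zone whose set $U$ contains some $i\in F$ takes place in the same block or below it. It has $x\ge x_0$, hence $g\le2g_0$, and all times of $F$ in its block are captured when it starts.

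Since $\gamma$ is constant in the zone, only $O(1)$ of these later cuts have $g<2\gamma$. For each of the others, (F2) gives $\lfloor g/2\rfloor$ consecutive integers outside $F$ within $[i-2g,i]$. By Lemma 7, the times of $F$ contribute
$$O\big(|F|\log(4g_0/|F|)\big)=O\big(|F|\log J+g_0/J\big)$$
to $\sum|U|$ in this zone. The last step uses $a\log(b/a)\le a\log J+2b/J$.

Over all cuts, $\sum|F|\le(L+2)h$ and $\sum g_0\le(J+1)h$. This gives $O(L^2h)$. ∎

**Lemma 15.** *For some leaf, fewer than $\eta h$ times are right endpoints of hits.*

*Proof.* The run depends on the whole walk, so we fix its combinatorial shape before counting. The *pattern* of a leaf records the times at which its walk reaches a node of the scheme. For each $t$, it also records the number of items of $\sigma_t$ and the pair $(u,\lfloor\varrho\rfloor)$ that defines the waypoint. Given the pattern, $\sigma_t$ is a function of $Z_0,\dots,Z_t$.

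Suppose a leaf has at least $\eta h$ right endpoints of hits. Choosing greedily from the right, we get disjoint hits that cover all these endpoints. Their total length is at least $\eta h$. There are fewer than $B^h$ choices for a pattern together with a family of disjoint intervals. Fix one choice, and count the leaves consistent with it, level by level.

Consider one of the intervals $(t,i]$. The first node of the scheme reached at or after time $t$ determines $Z_0,\dots,Z_t$, hence $\sigma_t$. Since $i$ is good, the node reached at time $i$ is at least $(i-t)/2$ levels lower. Its label lies in $\mathrm{List}(\sigma_t,i)$, and $i-t^-(\sigma_t)\le(2k+1)(i-t)$. So the number of choices for this node is at most
$$B\cdot B^{3(2k+1)(i-t)}\le B^{10k(i-t)}\le D^{(i-t)/4}.$$
Without the restriction there would be at least $D^{(i-t)/2}$ choices. Different intervals concern different levels. So a fraction at most $D^{-\eta h/4}\le B^{-h}$ of the leaves is consistent with our choice. The union bound leaves at least one leaf. ∎

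*Proof of Lemma 9.* Take the leaf given by Lemma 15. Its run has length at most $500h$, and its stacks are admissible by Lemma 13. By Lemmas 12, 14 and 15, it has at least $3\eta h-\eta h-\eta h$ recruits, all fresh. ∎

This completes the proof of Theorem 2.

## 8 Proofs for the whole swarm

### 8.1 Amplification

*Proof of Lemma 11.* Put
$$B=M_0^{30},\qquad h=\lceil CL(\log M/\log B+3)\rceil,\qquad D=B^{\lceil CL^3+\kappa\rceil}.$$
Then $h\log B=O(L\log M)$, so $(4D)^{h+1}=M^{O(L(\kappa+L^3))}$. Moreover $\log h\le J$, and $h,J\le\log n$.

Given $X'$ and $r$, pack hubs of size $M_0$ by Lemma 4. Let $Y$ be the set of these hubs, with the metric $d'$. Suppose $X'$ contains a binary tree with at least $(4D)^{h+1}$ nodes and depth at most $r$. We show that $Y$ has a $(D,h,B,11\alpha r)$-scheme.

The whole tree is the part of level 0. For $j\le h$, a part of level $j$ has at least $(4D)^{h+1-j}$ nodes. Cut it by Lemma 2 with $w=(4D)^{h-j}$, which gives at least $2D$ subparts. Form its $D$-core, and take $D$ far subparts as the parts of level $j+1$ below it.

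The core has at least $D\ge M_0^\kappa$ nodes. Label the part $P$ by a hub of radius at most $2\alpha\rho(P)$ that meets its core. The parts of one level are disjoint, so a hub labels at most $M_0\le B$ of them. Lemma 5 bounds the path lengths. So levels $0,\dots,h$ form the required scheme.

By Theorem 2, GROW returns a digraph of out-degree at most $M_0^{60}$ in which $M$ hubs are within distance $O(L\alpha r)$ of one hub. Take a shortest-path tree. Apply Lemma 1 with $b=M_0$, and then Lemma 6 with $Q=1$. Each costs a constant factor. Keep the $M$ shallowest robots, and fail if the size or the depth is not as required. The running time is $n^{O(1)}B^{O(hJL^3)}=n^{O(1)}M^{O(JL^4)}$. ∎

### 8.2 Connecting the hubs

*Proof of Theorem 3.* Put $w_0=1$, $w_1=2^{16}$ and $w_{j+1}=w_j^2$ for $j\ge1$. Let $Q=O(\log\log n)$ be the largest index with $w_Q^2\le n$. For $1\le j\le Q$, put $H_j=w_j^{1/4}$ and $M_j=\lfloor H_j^{1/\kappa}\rfloor$.

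**The network.** Layer $j$ is a packing of hubs of size $M_j$ in $X$, given by Lemma 4. If $M_j=1$, it consists of all single robots. Layer 0 consists of all single robots, and we put $M_0=1$. Join $s$ to layer $Q$, and each layer to the one below, by all possible arcs with cost $d'$. A hub of layer $j$ has capacity $w_j^2$. Compute an integral minimum-cost flow of value $\lceil n/2\rceil$ from $s$ to layer 0.

**A cheap flow exists.** Cut an optimal wake-up tree by Lemma 2 with $w=w_Q$, giving the parts of level $Q$. For $j=Q,\dots,1$, cut each part of level $j$ with $w=w_{j-1}$. Form its $H_j$-core and keep only its far subparts.

The first cut discards at most $\sqrt n\le n/4$ robots. A part of level $j$ discards at most $(2H_j+1)w_{j-1}\le3w_j^{3/4}$ robots, which is a fraction at most $3w_j^{-1/4}$ of it. These fractions sum to less than $1/4$. So at least $n/2$ robots survive to level 0.

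Assign to each part $P$ of level $j\ge1$ a hub of layer $j$ that meets its core and has radius at most $2\alpha\rho(P)$. Route each surviving robot through the hubs of its parts. A hub of layer $j$ is assigned to at most $M_j$ parts, so it carries at most $2w_jM_j\le w_j^2$ routes. By Lemma 5, every route costs at most $11\alpha\,\mathrm{OPT}$.

**From the flow to a tree.** It follows that at least $n/4$ robots are within distance $22\alpha\,\mathrm{OPT}$ of $s$ in the support of the computed flow. Take a shortest-path tree of this support. A hub of layer $j$ has at most $w_j^2$ children, and $s$ has at most $n<w_Q^4$.

Apply Lemma 1, using $b=\max(2,M_j)$ for children in layer $j$. For $j\ge1$ we have $\log b=\Omega((\log w_j)/\kappa)$, and there are at most $w_j^4$ siblings. For $j=0$, the number of siblings is bounded. So depths grow by a factor $O(\kappa)$, and every hub $a$ now has at most $3|a|$ children.

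Each robot lies in at most $Q+2$ hubs. Lemma 6 therefore gives a wake-up tree in which at least $n/4$ robots have depth $O(\alpha\kappa\lambda)\,\mathrm{OPT}$. Keep the $\lceil n/4\rceil$ shallowest robots. Attach the remaining robots to them, at most three to each, by edges of length at most $3R$. A last application of Lemma 1 with $b=1$ costs a constant factor. ∎

### 8.3 Degree bounds

*Proof of Corollary 1.* We may assume $\Delta(v)\le n$. Put $b(v)=\Delta(v)-1$. Guess a leaf of an optimal tree and use it as the root. Replace each vertex $v$ by $b(v)-1$ robots at the same position, and add a source at the root. A path through the copies of $v$ has room for $b(v)$ children. So the optimal makespan is at most the optimal diameter.

Apply Theorem 1 to these at most $n^2$ robots. Merge the copies of each vertex, merge the source with the root, and take a shortest-path tree. A vertex $v$ now has at most $2b(v)-2$ children, and the root has at most one more. Pair up the children of each vertex, and attach the farther member of each pair to the nearer one. This multiplies depths by at most 3 and leaves at most $b(v)$ children at each $v$. The diameter is at most twice the depth. ∎
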